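\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Risk}{\mathfrak{R}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\red}[1]{\xrightarrow{\ #1\ }}

\title{Learning linear dynamical systems is equivalent to Gaussian denoising}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study what a single trajectory of length $T$, driven by standard Gaussian noise, reveals about the system matrix $A^*\in\R^{n\times n}$. We show that once $T\gtrsim n\log n$, the trajectory can be converted in polynomial time into a matrix distributed as $A^*$ plus white Gaussian noise of size $O(T^{-1/2})$, up to a negligible error in total variation. Only a bound on $\norm{A^*}_2$ is needed, so unit roots and explosive modes are allowed. For strictly stable systems we give conversions in both directions that lose only a fraction $\varepsilon$ of the sample size. Both directions can fail when $T\lesssim n$. The conversions do not depend on the constraint set, the loss or the statistical task, so they transfer upper bounds, lower bounds, sharp constants and computational hardness. As examples, we obtain (i) the local minimax risk under every convex constraint and in every norm, to within a factor $1\pm\varepsilon$, in terms of the Gaussian sequence model; (ii) the exact minimax constant for sparse systems; (iii) a gap between statistical and computational sample complexity, under the planted clique hypothesis.
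\end{abstract}

\section{Introduction}

Our object of study is one trajectory of the linear dynamical system (LDS)
\begin{equation}\label{eq:lds}
x_{t+1}=A^*x_t+\eta_{t+1},\qquad t=0,\dots,T-1,\qquad x_0=0,
\end{equation}
where $A^*\in\R^{n\times n}$ is unknown and the $\eta_t$ are independent $N(0,I_n)$ vectors. Much of the finite-time theory of this model concerns ordinary least squares (OLS). For strictly stable $A^*$, with $J(A^*)=\sum_{k\ge0}\norm{(A^*)^k}_2$, Jedra and Proutiere \cite{JP} proved that with probability at least $1-\delta$,
\begin{equation}\label{eq:ols}
\norm{\widehat A_{\rm OLS}-A^*}_2\lesssim\sqrt{\frac{n+\log(1/\delta)}{T}}
\qquad\text{if}\qquad T\gtrsim J^2(A^*)\,(n+\log(1/\delta)).
\end{equation}

Tyagi and Efimov \cite{TE} asked what is gained when $A^*$ is known to lie in a convex set $\cK$. They view this as a dynamical version of shape constrained regression, whose basic model is
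\begin{equation}\label{eq:gsm}
Y=A^*+\sigma G,\qquad G_{ij}\ \text{i.i.d.}\ N(0,1).
\end{equation}
Their bounds for constrained least squares resemble those for \eqref{eq:gsm} with $\sigma\asymp T^{-1/2}$. They point out three shortcomings: there is an additional term involving Talagrand's $\gamma_1$ functional, strict stability is required, and the controllability Gramian does not appear. Behind all three lies one question. \emph{Is learning from a trajectory the same statistical problem as \eqref{eq:gsm}?}

The question goes beyond any one error bound, as the following examples show.
\begin{enumerate}
\item ({\bf Example 1}) $\cK$ is an arbitrary convex set and the error is measured in an arbitrary norm. What is the best possible risk? Least squares cannot be expected to answer this, since it can be suboptimal by a polynomial factor even in \eqref{eq:gsm} \cite{Chat}.
\item ({\bf Example 2}) $A^*$ has at most $k$ non-zero entries. In \eqref{eq:gsm} the minimax risk is known with its leading constant \cite{DJHS}. Does dependence in time change that constant?
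\item ({\bf Example 3}) A hidden group of $k$ coordinates weakly drives another such group. Can an efficient algorithm detect this from as short a trajectory as exhaustive search can?
\end{enumerate}

\subsection{Our contributions}

We answer the question by constructing maps between the two kinds of data. Each map runs in polynomial time, and its output is within total variation distance $\delta$ of the target law, uniformly over a class of matrices. In this summary, $\delta$ is an inverse polynomial in $n$ and $T$ is at most a polynomial in $n$.
\begin{enumerate}
\item {\bf Arbitrary systems} (Theorem \ref{thm:any}). If $\norm{A^*}_2\le R$ and $T\gtrsim_R n\log n$, the trajectory can be converted into \eqref{eq:gsm} with $\sigma\asymp_R T^{-1/2}$. Nothing else is assumed about the spectrum or the Jordan structure. Thus every guarantee for the Gaussian sequence model is also a guarantee for system identification.
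\item {\bf Stable systems} (Theorem \ref{thm:stable}). On a spectral norm ball of radius $\asymp\varepsilon/J(B)$ around a stable matrix $B$, the trajectory is sandwiched between the Gaussian models with information matrices $(1-\varepsilon)T\Sigma_B$ and $(1+\varepsilon)T\Sigma_B$. Here $\Sigma_B$ is the Gramian. Stability affects only the radius and the burn-in time. There is also a global version.
\item {\bf The threshold} (Theorem \ref{thm:sharp}). Both directions can fail when the sample size is below a constant multiple of $n$. The burn-in time is therefore optimal in $n$ up to one logarithm.
\end{enumerate}
Corollaries \ref{cor:convex}--\ref{cor:hard} apply these results to the three examples.

Our hypotheses differ from those of \cite{TE} in two ways. We need Gaussian noise of known covariance, whereas \cite{TE} allows subgaussian noise. We also need $T\gtrsim n\log n$, whereas some bounds in \cite{TE} apply to much shorter trajectories. Our results do not concern the constrained least squares estimator itself.

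\subsection{Related work}

\paragraph{Learning unstructured LDS.} Finite-time bounds for OLS cover stable \cite{JP}, marginally stable \cite{Sim} and certain explosive systems \cite{SR}. Zhou and Tu \cite{ZT} recently matched the instance-specific asymptotic error of OLS up to a constant factor in the Frobenius norm. For explosive systems such as $A^*=2I_n$, $n\ge2$, OLS is inconsistent \cite{PM,SR}. Theorem \ref{thm:any} includes these systems.

\paragraph{Learning structured LDS.} Sparse, linearly restricted and norm-regularized models are treated in \cite{BM,ZC,MB}. General convex constraints are treated in \cite{TE}, which is the closest work to ours, and with missing observations in \cite{RTW}. These papers bound the error of particular estimators. We compare the experiments themselves, which makes results such as those of \cite{Chat,Ney,John} available without new proofs.

\paragraph{Comparison of experiments.} The framework is due to Blackwell and Le Cam \cite{LC}. Asymptotic equivalence to Gaussian models is known for nonparametric regression \cite{BL}, autoregression \cite{GN}, stationary Gaussian sequences \cite{GNZ} and ergodic diffusions \cite{DR}. In those results the state dimension is fixed, and the processes are ergodic. Allowing a few additional observations is a device used in \cite{LZ}. Efficient reductions between high-dimensional models with independent noise are developed in \cite{MW,BBH,BH}. We know of no earlier reduction for a trajectory whose length is nearly linear in its dimension, or for explosive systems.

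\paragraph{Origins of the techniques.} Conditioning on part of a Markov field to make the rest independent is Besag's coding method \cite{Bes}. Conditioning on a deliberately noisy copy of the data is used in data fission \cite{LDWR}. Gaussian vectors are commonly sampled through polynomial approximations of a matrix square root \cite{CS}. The main new step in Theorem \ref{thm:any} does this for an \emph{unknown} matrix, accessible only through noisy products, and arranges for the total noise to be white. It is similar in spirit to a Bernoulli factory \cite{KO}. The predictable weights in Theorem \ref{thm:stable} follow the idea of online debiasing \cite{DMST,DJM}, and fixing the total information in advance goes back to sequential estimation \cite{LS}.

\section{Problem setup and results}

\paragraph{Notation.} We write $\norm{\cdot}_2$ for the Euclidean and spectral norms, $\norm{\cdot}_F$ for the Frobenius norm, and $\ip{X}{Y}=\Tr(X^\top Y)$. The symbols $G,G',G'',G_k$ denote independent matrices with i.i.d.\ $N(0,1)$ entries. The letters $c,C$ denote positive universal constants that may change between occurrences. Throughout, $T\ge2$, $\delta\in(0,1/2]$ and
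\[
\ell:=\log(T/\delta).
\]

\subsection{Setup}

From now on the system matrix is called $A$. We compare two experiments indexed by it.
\begin{itemize}
\item In $\cL_T$ we observe $x_1,\dots,x_T$ from \eqref{eq:lds}.
\item In $\cG(\Lambda)$, for a known $\Lambda\succ0$, we observe $Y=A+G\Lambda^{-1/2}$. For a scalar $t$ we write $\cG(t)=\cG(tI_n)$, which is \eqref{eq:gsm} with $\sigma=t^{-1/2}$.
\end{itemize}
For strictly stable $A$, the Gramian $\Sigma_A=\sum_{k\ge0}A^k(A^k)^\top$ satisfies $I_n\preceq\Sigma_A\preceq J^2(A)I_n$. For strictly stable $B$, put
\[
\cA(B,\varepsilon)=\Big\{A:\ \norm{A-B}_2\le\frac{\varepsilon}{400J(B)}\Big\}.
\]

\subsection{Preliminaries}

\begin{definition}[Reduction]
Let $\mathcal E,\mathcal F$ be experiments indexed by $A\in\cA$. We write $\mathcal E\red{\delta}\mathcal F$ on $\cA$ if there is a randomized map, not depending on $A$, with the following property. For every $A\in\cA$, it sends the observation of $\mathcal E$ to an output whose law is within total variation distance $\delta$ of the observation of $\mathcal F$.
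\end{definition}

A reduction is \emph{efficient} if it uses a number of real arithmetic operations, comparisons, elementary functions and Gaussian draws that is polynomial in $n$ and $T$. All matrix square roots computed below may be replaced by Cholesky factors.

If $\mathcal E\red{\delta}\mathcal F$, any procedure for $\mathcal F$ can be composed with the map. For a loss with values in $[0,M]$, this changes its risk by at most $M\delta$, at every $A\in\cA$. So upper bounds pass from $\mathcal F$ to $\mathcal E$ and lower bounds pass from $\mathcal E$ to $\mathcal F$, on every subset of $\cA$. For an efficient reduction, the same holds within the class of polynomial-time procedures.

\subsection{Main results}

\begin{theorem}[Without stability]\label{thm:any}
There is a universal constant $C_1$ such that the following holds for every $R\ge1$. If $T\ge C_1R^8(n+\ell)\ell$, then there is an efficient reduction
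\[
\cL_T\red{\delta}\cG\Big(\frac{T}{C_1R^8}\Big)\qquad\text{on }\{A:\norm{A}_2\le R\}.
\]
\end{theorem}

We have not optimized the powers of $R$. For stable systems there is a converse, and the loss in sample size can be made arbitrarily small.

\begin{theorem}[Equivalence for stable systems]\label{thm:stable}
There is a universal constant $C_2$ such that the following holds for every $\varepsilon\in(0,1/2]$, with efficient reductions.
\begin{enumerate}
\item[(a)] Let $B$ be strictly stable and $J=J(B)$. If $T\ge C_2J^2\varepsilon^{-2}(n+\ell)\ell$, then
\[
\cG\big((1+\varepsilon)T\Sigma_B\big)\red{\delta}\cL_T\red{\delta}\cG\big((1-\varepsilon)T\Sigma_B\big)\qquad\text{on }\cA(B,\varepsilon).
\]
\item[(b)] Let $J\ge1$. If $T\ge C_2J^2\varepsilon^{-3}(n+\ell)\ell$, then
\[
\cG\big((1+\varepsilon)J^2T\big)\red{\delta}\cL_T\red{\delta}\cG\big((1-\varepsilon)T\big)\qquad\text{on }\{A:J(A)\le J\}.
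\]
\end{enumerate}
\end{theorem}

The ball in (a) is larger than the OLS error \eqref{eq:ols}, and its radius need not shrink with $T$. The proof of (b) shows how a suitable center $B$ can be learned from an initial part of the trajectory.

\begin{theorem}[A sample size of order $n$ is necessary]\label{thm:sharp}
The following hold for all sufficiently large $n$, even for inefficient maps.
\begin{enumerate}
\item[(a)] If $T\le n-2$ and $t\ge C\log n$, there is no reduction $\cL_T\red{1/4}\cG(t)$ on $\{\norm{A}_2\le3\}$.
\item[(b)] Fix $r\in(0,1]$. If $t\le n/100$, there is no reduction $\cG(t)\red{1/2}\cL_2$ on $\{\norm{A}_2\le r\}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Let $\cK\ni A$ be closed and convex, and let $\widehat A$ be the projection of $Y=A+\sigma G$ on $\cK$. Then $\norm{\widehat A-A}_F^2\le\sigma\ip{G}{\widehat A-A}$. So the error is at most $\sigma$ times the supremum of $\ip{G}{\cdot}$ over the unit ball of the tangent cone at $A$. By Theorem \ref{thm:any}, this classical bound is available for every bounded system, and it has no $\gamma_1$ term.
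\end{remark}

\begin{remark}
At any given $A$, the laws of $\cG((1\pm\varepsilon)\Lambda)$ and $\cG(\Lambda)$ are within total variation distance $Cn\varepsilon$. Hence in Theorem \ref{thm:stable}(a) the Le Cam distance between $\cL_T$ and $\cG(T\Sigma_B)$ is at most $\delta+Cn\varepsilon$. With the smallest admissible $\varepsilon$, this gives asymptotic equivalence in the usual sense when $T$ exceeds $J^2n^3$ by logarithmic factors. Giving up a fraction $\varepsilon$ of the sample is what lets the theorem apply down to $T\asymp n\log n$.
\end{remark}

\subsection{Instantiating our results on examples}

\paragraph{Example 1 (any convex set, any norm).} Given a set $\cK$ and a seminorm $\norm{\cdot}$, let $\Risk(\mathcal E)=\inf_{\widehat A}\sup_{A\in\cK}\E\norm{\widehat A-A}$ be the minimax risk in the experiment $\mathcal E$.

\begin{corollary}\label{cor:convex}
Assume the conditions of Theorem \ref{thm:stable}(a) with $\delta=T^{-3}$. For every non-empty compact convex $\cK\subset\cA(B,\varepsilon)$ and every seminorm,
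\[
(1-\varepsilon)\,\Risk\big(\cG(T\Sigma_B)\big)\le\Risk(\cL_T)\le(1+\varepsilon)\,\Risk\big(\cG(T\Sigma_B)\big).
\]
\end{corollary}

The dynamics thus enter the local risk only through the Gramian. This covers the spectral norm and individual coefficients as well as the Frobenius norm.

\paragraph{Example 2 (sparse systems).} For $k\asymp n$, the Frobenius error bound of \cite{TE} contains an extra term $(n\log n)^{3/2}/T$. The LASSO attains the order $\sqrt{k\log n/T}$ \cite{BM}. We identify the constant.

\begin{corollary}\label{cor:sparse}
Let $n\to\infty$ with $1\le k\le n$ and $T/((n+\log T)\log T)\to\infty$. Let $\cK$ be the set of matrices with at most $k$ non-zero entries and $\norm{A}_2\le1/2$. Then
\[
\inf_{\widehat A}\sup_{A\in\cK}\E\norm{\widehat A-A}_F^2=(2+o(1))\,\frac{k\log(n^2/k)}{T},
\]
and a polynomial-time estimator attains this value.
\end{corollary}

\paragraph{Example 3 (a computational barrier).} Fix $\alpha\in(0,1/2)$ and let $k=\lfloor n^\alpha\rfloor$. We test
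\begin{equation}\label{eq:test}
A=0\qquad\text{against}\qquad A=(kn)^{-1/2}\,\mathbf 1_{P}\mathbf 1_{P'}^\top,
\end{equation}
where $P,P'$ are unknown $k$-subsets of $\{1,\dots,n\}$. The \emph{bipartite planted clique} problem is to distinguish an $n\times n$ matrix of independent fair bits from one in which a random $k\times k$ submatrix has been set to $1$. For this range of $k$, it is conjectured that no polynomial-time test has vanishing error (see \cite{MW,BBH}).

\begin{corollary}\label{cor:hard}
If $T\ge Cn\log n$, some test for \eqref{eq:test} has error tending to zero. If $T\le ckn/\log n$, a polynomial-time test for \eqref{eq:test} with error tending to zero yields such a test for bipartite planted clique, in the same model of computation.
\end{corollary}

\section{Proof of main results}

Section \ref{sec:tools} contains five lemmas. The three theorems are then proved in order.

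\subsection{Technical tools}\label{sec:tools}

We use the following standard facts; see \cite{Ver} for the first three.
\begin{itemize}
\item The unit sphere of $\R^p$ has a subset of at most $9^p$ points $u$ such that $\norm{M}_2\le2\max_u|u^\top Mu|$ for every symmetric $M$.
\item For $G\in\R^{n\times n}$, we have $\norm{G}_2\le2\sqrt n+s$ with probability at least $1-e^{-s^2/2}$.
\item (Hanson--Wright) For $g\sim N(0,Q)$, the probability that $|\norm{g}_2^2-\Tr Q|>s$ is at most $2\exp(-c\min\{s^2/\norm{Q}_F^2,\,s/\norm{Q}_2\})$.
\item By Pinsker's inequality, $N(\mu,Q)$ and $N(0,I)$ are within total variation distance $\norm{\mu}_2+C\norm{Q-I}_F$.
\end{itemize}

The first lemma uses a fixed-design regression to answer queries that are chosen adaptively.

\begin{lemma}\label{lem:query}
Let $X=\Theta Z+S^{1/2}G\in\R^{n\times N}$, where $Z\in\R^{p\times N}$ is known and $\Theta$ and $S\succ0$ are unknown. Suppose that at most $N-p$ queries $z_1,z_2,\ldots\in\R^p$ are asked, each depending on the earlier answers and on independent randomness. Call the $i$th query \emph{admissible} if $\sum_{j\le i}z_jz_j^\top\preceq ZZ^\top$. There is an efficient procedure, using only $X$ and $Z$, that answers as long as the queries are admissible. Conditionally on the past, its $i$th answer has law $N(\Theta z_i,S)$.
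\end{lemma}

\begin{proof}
We construct orthonormal vectors $w_i\in\R^N$ with $Zw_i=z_i$. Let $\Pi$ be the projection on the orthogonal complement of $w_1,\dots,w_{i-1}$. Then
\[
(Z\Pi)(Z\Pi)^\top=ZZ^\top-\sum_{j<i}z_jz_j^\top\succeq z_iz_i^\top .
\]
Hence $Z\Pi w=z_i$ has a solution in the range of $\Pi Z^\top$ with $\norm{w}_2\le1$. The subspace $\operatorname{range}(\Pi)\cap\ker Z$ is orthogonal to $w$ and has dimension at least $N-(i-1)-p\ge1$. Adding a suitable vector from it to $w$ gives a unit vector $w_i$.

The answer is $Xw_i=\Theta z_i+S^{1/2}Gw_i$. The past is determined by $Gw_1,\dots,Gw_{i-1}$ and the independent randomness. By induction and rotation invariance, $G\Pi$ has the conditional law of $G'\Pi$ given the past. So $Gw_i$ is conditionally $N(0,I_n)$.
\end{proof}

The next lemma needs no upper bound on the covariance, which matters for explosive systems. Its distance argument is familiar from smoothed analysis \cite{SST}.

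\begin{lemma}\label{lem:smin}
Let $Z\in\R^{p\times N}$ have jointly Gaussian entries with covariance matrix $\succeq\kappa^2I_{pN}$. If $N\ge Cp$, then $ZZ^\top\succeq(\kappa^2N/8)I_p$ with probability at least $1-e^{-cN}$.
\end{lemma}

\begin{proof}
In law, $Z=\kappa(G+M)$ with $M$ independent of $G$. Condition on $M$, fix a unit vector $u$, and rotate so that $u$ is the first basis vector. Then $1/(u^\top(ZZ^\top)^{-1}u)$ is the squared distance from the first row of $Z$ to the span of the other rows. Given those rows, it is $\kappa^2$ times a non-central $\chi^2_{N-p+1}$ variable, which stochastically dominates the central one. So it is at least $\kappa^2N/4$ with probability at least $1-e^{-cN}$. A union bound over $9^p$ vectors $u$ gives $\norm{(ZZ^\top)^{-1}}_2\le8/(\kappa^2N)$.
\end{proof}

\begin{lemma}\label{lem:perturb}
If $\norm{A-B}_2\le\kappa/J(B)$ with $\kappa\le1/2$, then $J(A)\le2J(B)$ and
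\[
(1+\kappa)^{-2}\Sigma_B\preceq\Sigma_A\preceq(1-\kappa)^{-2}\Sigma_B .
\]
\end{lemma}

\begin{proof}
Put $\Delta=A-B$. Expand the powers of $B+\Delta$ and group the terms by the number of factors $\Delta$. This gives $J(A)\le\sum_{i\ge0}J(B)^{i+1}\norm{\Delta}_2^i\le2J(B)$.

For $|z|=1$, let $F_A(z)=(I_n-zA)^{-1}$. By Parseval's identity, $\Sigma_A$ is the average of $F_AF_A^{\mathsf H}$ over the unit circle. Moreover $F_A=F_B(I_n-z\Delta F_B)^{-1}$ and $\norm{\Delta F_B}_2\le\kappa$. The singular values of the last factor of $F_A$ therefore lie between $(1+\kappa)^{-1}$ and $(1-\kappa)^{-1}$, which proves the claim.
\end{proof}

The following is a blockwise form of the Gram matrix estimate in \cite{JP}.

\begin{lemma}\label{lem:gram}
Let $J(A)\le J$ and $\kappa,\delta'\in(0,1)$. Let $\mathcal I$ be a fixed set of $m\ge CJ^2\kappa^{-2}(n+\log(1/\delta'))$ times. With probability at least $1-\delta'$,
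\[
(1-\kappa)\Sigma_A\preceq\frac1m\sum_{t\in\mathcal I}x_tx_t^\top\preceq(1+\kappa)\Sigma_A .
\]
\end{lemma}

\begin{proof}
Fix $u$ with $u^\top\Sigma_Au=1$, so that $\norm{u}_2\le1$. Let $Q$ be the covariance matrix of $(\ip{u}{x_t})_{t\in\mathcal I}$. The linear map from the noise sequence to the trajectory has norm at most $J$, so $\norm{Q}_2\le J^2$. Next, $\E x_tx_t^\top=\Sigma_A-A^t\Sigma_A(A^t)^\top$ and
\[
\sum_{t\ge0}u^\top A^t\Sigma_A(A^t)^\top u\le\norm{\Sigma_A}_2\,u^\top\Sigma_Au\le J^2 .
\]
Thus $m-J^2\le\Tr Q\le m$ and $\norm{Q}_F^2\le mJ^2$. Since $J^2\le\kappa m/4$, the Hanson--Wright inequality gives $|\sum_{t\in\mathcal I}\ip{u}{x_t}^2-m|\le\kappa m/2$, except with probability $2e^{-c\kappa^2m/J^2}$. Take a union bound over $9^n$ vectors $\Sigma_A^{1/2}u$.
\end{proof}

\begin{lemma}\label{lem:complete}
Let $w_t\in\R^n$, for $t_0\le t<T$, be functions of $x_0,\dots,x_t$. Suppose that $V=\sum_tw_tw_t^\top\preceq vI_n$ almost surely, where $v$ is deterministic. Conditionally on $x_0,\dots,x_{t_0}$, the matrix
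\[
\sum_t\eta_{t+1}w_t^\top+G'(vI_n-V)^{1/2}
\]
has i.i.d.\ $N(0,v)$ entries.
\end{lemma}

\begin{proof}
For a fixed matrix $F$, the partial products of $\exp(\mathrm i\ip{\eta_{t+1}}{Fw_t}+\frac12\norm{Fw_t}_2^2)$ form a bounded martingale of mean one. Integrating out $G'$ first, the conditional characteristic function of the displayed matrix at $F$ equals $e^{-v\norm{F}_F^2/2}$ times the mean of the full product.
\end{proof}

\subsection{Proof of Theorem \ref{thm:any}}

We first extract a regression with exactly Gaussian noise, in which $A$ is multiplied by an unknown matrix $S$. We then undo $S$ by a Neumann series, evaluated through Lemma \ref{lem:query}. The resulting noise is Gaussian, but its covariance depends on $A$. The same queries are used to generate the complementary noise that makes the total white.

\paragraph{Step 1: A regression inside the trajectory.} Let $N=\lfloor T/3\rfloor$. For $i\le N$, draw independent $g_i\sim N(0,I_n)$ and put $u_i=x_{3i-1}+g_i$. Condition on all the $u_i$ and on all states other than $x_2,x_5,\dots,x_{3N-1}$. The variable $x=x_{3i-1}$ enters the joint density only through the factor
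\[
\exp\Big(-\tfrac12\norm{x-Ax_{3i-2}}_2^2-\tfrac12\norm{x_{3i}-Ax}_2^2-\tfrac12\norm{u_i-x}_2^2\Big).
\]
So these $N$ states are conditionally independent, and
\[
x_{3i-1}\sim N\big(S(Ax_{3i-2}+A^\top x_{3i}+u_i),\,S\big),\qquad S:=(2I_n+A^\top A)^{-1}.
\]
This is the setting of Lemma \ref{lem:query}, with $p=3n$ and $\Theta=S[A,\,A^\top,\,I_n]$. The design $Z$ has columns $(x_{3i-2},x_{3i},u_i)$.

The map from the trajectory to the noise sequence has norm at most $1+R\le2R$. The trajectory therefore has covariance $\succeq(2R)^{-2}I$. The entries of $Z$ are those of $x_1,\dots,x_{3N}$, some with independent noise added, so they obey the same bound. By Lemma \ref{lem:smin}, with probability at least $1-\delta/3$,
\begin{equation}\label{eq:budget}
ZZ^\top\succeq\frac{T}{128R^2}\,I_{3n}.
\end{equation}

\paragraph{Step 2: Two power series.} Define
\[
s=\frac1{2+R^2}\le\frac13,\qquad \rho=1+\frac s2,\qquad\gamma_k=(1+sk)^2,\qquad v=\frac{16}{s},\qquad\Psi=\rho(I_n-S).
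\]
Since $sI_n\preceq S\preceq I_n/2$, the matrix $\Psi$ is positive definite and $\psi:=\norm{\Psi}_2\le1-s/2$.

For a power series $f=\sum_kf_kz^k$, let $\norm{f}_*=\sum_k\gamma_k|f_k|$. This norm is submultiplicative, because $\gamma_{j+k}\le\gamma_j\gamma_k$. Put
\[
h(z)=\Big(1-\frac z\rho\Big)\sum_{k\ge0}\frac{z^{2k}}{\gamma_k^2}.
\]
Using $1+\gamma_1\le3$ and $\gamma_{2k}\le4\gamma_k$, we get $\norm{h}_*\le12\sum_k\gamma_k^{-1}\le12(1+1/s)\le v$. As $\sum_i|\binom{1/2}{i}|=2$, the series
\[
q(z)=\sum_{k\ge0}a_kz^k:=\sqrt v\,\sum_{i\ge0}\binom{1/2}{i}\Big(-\frac{h(z)}{v}\Big)^i
\]
converges in $\norm{\cdot}_*$ and satisfies
\begin{equation}\label{eq:q}
q^2+h=v,\qquad\norm{q}_*\le2\sqrt v .
\end{equation}
The coefficients $a_k$ are real and depend only on $R$. They are computed recursively from $q^2=v-h$, starting with $a_0=\sqrt{v-1}$.

\paragraph{Step 3: The algorithm.} Let $m=\lceil6\ell/s\rceil$ and $\lambda^2=vT/(C_1R^8)$. Draw one $n\times n$ matrix $G'$ and set $W_m=0$. For $k=m-1,\dots,0$, submit the $n$ columns of
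\[
Q_k=\gamma_k\begin{bmatrix}\lambda\rho^{-k}I_n\\0\\-\rho W_{k+1}\end{bmatrix}
\]
as queries to Lemma \ref{lem:query}. Collect the answers in a matrix $O_k$ and set
\[
W_k=\rho W_{k+1}+\gamma_k^{-1}O_k+a_kG' .
\]
The output is $W_0/\lambda$, or $0$ if some query is inadmissible. The algorithm does not use $A$, $S$ or $\Psi$. The hypothesis on $T$ ensures that the number of queries satisfies $mn\le N-3n$.

Consider the \emph{ideal run}, in which every query is answered by $O_k=\Theta Q_k+S^{1/2}G_k$ with independent $G_k$. By Lemma \ref{lem:query}, the real and ideal runs can be coupled so that they agree until the first inadmissible query. In the ideal run,
\[
W_k=\Psi W_{k+1}+\lambda\rho^{-k}SA+\gamma_k^{-1}S^{1/2}G_k+a_kG',
\]
and therefore
\begin{equation}\label{eq:W}
W_k=\lambda\rho^{-k}\big(I_n-(I_n-S)^{m-k}\big)A
+\sum_{j=k}^{m-1}\Psi^{j-k}\big(\gamma_j^{-1}S^{1/2}G_j+a_jG'\big).
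\end{equation}

\paragraph{Step 4: The ideal output has white noise.} By \eqref{eq:W}, the columns of $W_0$ are independent Gaussian vectors. The mean of $W_0$ is $\lambda A-\lambda(I_n-S)^mA$, and each column has covariance
\[
\Xi=S\sum_{j<m}\gamma_j^{-2}\Psi^{2j}+\Big(\sum_{j<m}a_j\Psi^j\Big)^2 .
\]
Since $S=I_n-\Psi/\rho$, extending both sums to infinity gives $h(\Psi)+q(\Psi)^2=vI_n$. Truncation changes the first term by at most $v\psi^m$ in spectral norm. By \eqref{eq:q}, it changes the second by at most $(2\sqrt v\,\psi^m)(4\sqrt v)$. Hence $\norm{\Xi/v-I_n}_2\le9\psi^m$. For the mean,
\[
v^{-1/2}\norm{\lambda(I_n-S)^mA}_F\le v^{-1/2}\lambda R\sqrt n\,\psi^m\le T\psi^m .
\]
Now $\psi^m\le e^{-sm/2}\le(\delta/T)^3$. So $W_0/\lambda$ is within total variation distance $CT\psi^m\le\delta/3$ of $A+(\sqrt v/\lambda)G$. This is the law of $\cG(T/(C_1R^8))$.

\paragraph{Step 5: Putting it together.} It remains to check that the queries are admissible. With probability at least $1-\delta/3$, all of $G',G_0,\dots,G_{m-1}$ have spectral norm at most $b:=C\sqrt{n+\ell}$. By \eqref{eq:q}, $\sum_{j>k}|a_j|\le2\sqrt v/\gamma_k\le8/(s\gamma_k)$. Also $\sum_i\psi^i\le2/s$. On this event, \eqref{eq:W} gives
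\[
\norm{W_{k+1}}_2\le\lambda R\rho^{-k-1}+\frac{10\,b}{s\gamma_k}.
\]
Since $\rho^{-2k}\le e^{-sk/2}$, we have $\sum_k\gamma_k^2\rho^{-2k}\le C/s$. Using $1/s\le3R^2$, we obtain
\[
\sum_{k<m}\norm{Q_k}_2^2\le\frac{C\lambda^2R^2}{s}+\frac{Cmb^2}{s^2}
\le\frac{CT}{C_1R^2}+CR^6(n+\ell)\ell\le\frac{T}{128R^2},
\]
provided $C_1$ is large enough. Together with \eqref{eq:budget}, this makes every query admissible. The real and ideal outputs thus agree with probability at least $1-2\delta/3$, and Step 4 completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:stable}}

\paragraph{Step 1: From the Gaussian model to the trajectory.} Let $\Lambda=(1+\varepsilon)T\Sigma_B$ in case (a), and $\Lambda=(1+\varepsilon)J^2TI_n$ in case (b). Given $Y$ from $\cG(\Lambda)$, draw $G'\in\R^{n\times T}$ and form
\[
X=[Y\Lambda^{1/2},\,G']=A[\Lambda^{1/2},\,0]+[G,\,G'].
\]
Apply Lemma \ref{lem:query} with $\Theta=A$, $S=I_n$ and $N=n+T$. Start from $x_0=0$ and let $x_{t+1}$ be the answer to the query $x_t$. This produces an exact trajectory as long as $\sum_tx_tx_t^\top\preceq\Lambda$. By Lemmas \ref{lem:perturb} and \ref{lem:gram}, a true trajectory satisfies
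\[
\sum_{t<T}x_tx_t^\top\preceq(1+\varepsilon/100)\,T\Sigma_A\preceq\Lambda
\]
with probability at least $1-\delta$. This proves the first reduction in both (a) and (b).

\paragraph{Step 2: A center and a partition of time.} We turn to the second reduction. Let $t_0=\lfloor\varepsilon T/8\rfloor$. In case (a), $B$ is given. In case (b), let $B$ be the OLS estimate from $x_0,\dots,x_{t_0}$, replaced by $0$ if it is not strictly stable. By \eqref{eq:ols}, $\norm{B-A}_2\le\varepsilon/(800J)$ with probability at least $1-\delta/4$. By Lemma \ref{lem:perturb}, in both cases we have, with at least this probability,
\begin{equation}\label{eq:center}
A\in\cA(B,\varepsilon),\qquad J(A)\le2J,\qquad J(B)\le2J .
\end{equation}

Let $L=\lceil\log_2(4T^2/\delta)\rceil\le C\ell$. Starting at time $t_0$, take consecutive blocks $\mathcal I_0,\dots,\mathcal I_L$ of lengths
\[
m_0=\lceil(1-\varepsilon/4)T\rceil,\qquad m_l=\Big\lceil\frac{\varepsilon T}{32}\Big(2^{-l}+\frac1L\Big)\Big\rceil\quad(1\le l\le L).
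\]
Their total length is at most $(1-3\varepsilon/16)T+L+1\le T-t_0$. Put
\[
z_t=\Sigma_B^{-1/2}x_t,\qquad H_l=\frac1{m_l}\sum_{t\in\mathcal I_l}z_tz_t^\top .
\]
Apply Lemma \ref{lem:gram} with $\delta'=\delta/(4(L+1))$, taking $\kappa=\varepsilon/100$ on $\mathcal I_0$ and $\kappa=1/4$ on the other blocks. The hypothesis on $T$ makes each block long enough. Combining this with Lemma \ref{lem:perturb}, we find an event $\Omega$ of probability at least $1-\delta/2$ on which \eqref{eq:center} holds and
\[
\norm{H_0-I_n}_2\le\varepsilon/40,\qquad\norm{H_l-I_n}_2\le1/2\quad(1\le l\le L).
\]

\paragraph{Step 3: Predictable weights.} Define
\[
M_{-1}=I_n,\qquad M_l=(I_n-H_l)M_{l-1},\qquad w_t=\frac1{m_l}M_{l-1}^\top z_t\quad(t\in\mathcal I_l).
\]
Then $w_t$ is a function of $x_0,\dots,x_t$. Block $l$ contributes $H_lM_{l-1}=M_{l-1}-M_l$ to $\sum_tz_tw_t^\top$, so
\begin{equation}\label{eq:tele}
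\sum_tx_{t+1}w_t^\top=A\Sigma_B^{1/2}(I_n-M_L)+\sum_t\eta_{t+1}w_t^\top .
\end{equation}
Block $l$ contributes $M_{l-1}^\top H_lM_{l-1}/m_l$ to $\sum_tw_tw_t^\top$. On $\Omega$ we have $\norm{M_l}_2\le2^{-l}\varepsilon/40$ for $l\ge0$, and hence
\[
\Big\|\sum_tw_tw_t^\top\Big\|_2\le\frac{1+\varepsilon/40}{(1-\varepsilon/4)T}
+\sum_{l\ge1}\frac32\Big(\frac{\varepsilon}{40}\Big)^2\,4^{1-l}\,\frac{32\cdot2^l}{\varepsilon T}
\le\frac{1+\varepsilon/2}{T}=:v .
\]
Let $\widetilde w_t=w_t$ if $\sum_{t'\le t}w_{t'}w_{t'}^\top\preceq vI_n$, and $\widetilde w_t=0$ otherwise. Then $V=\sum_t\widetilde w_t\widetilde w_t^\top\preceq vI_n$ always, and $\widetilde w_t=w_t$ for all $t$ on $\Omega$.

\paragraph{Step 4: Putting it together.} Let $v'=((1-\varepsilon)T)^{-1}-v\ge\varepsilon/(2T)$. Define
\begin{align*}
U&=\sum_tx_{t+1}\widetilde w_t^\top+G'(vI_n-V)^{1/2}+\sqrt{v'}\,G'',\\
U^\circ&=A\Sigma_B^{1/2}+\sum_t\eta_{t+1}\widetilde w_t^\top+G'(vI_n-V)^{1/2}+\sqrt{v'}\,G''.
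\end{align*}
The matrix $U$ is computed from the data. By Lemma \ref{lem:complete}, conditionally on $B$, the matrix $U^\circ\Sigma_B^{-1/2}$ has exactly the law of $\cG((1-\varepsilon)T\Sigma_B)$. On $\Omega$, \eqref{eq:tele} gives $U-U^\circ=-A\Sigma_B^{1/2}M_L$, whose Frobenius norm is at most $4J^2\sqrt n\,2^{-L}$.

Condition on everything except $G''$. Then $U$ and $U^\circ$ are Gaussian with the same covariance, and on $\Omega$ their laws are within total variation distance
\[
4J^2\sqrt n\,2^{-L}/\sqrt{v'}\le T^22^{-L}\le\delta/4 .
\]
So the laws of $(B,U)$ and $(B,U^\circ)$ are within distance $\delta$. In case (a), output $U\Sigma_B^{-1/2}$. In case (b), add to this matrix independent Gaussian rows with covariance $(I_n-\Sigma_B^{-1})/((1-\varepsilon)T)$. This is possible because $\Sigma_B\succeq I_n$. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}

\paragraph{Part (a).} Let $p=n-2$ and write the state as $(y,w,z)\in\R\times\R\times\R^p$. With $P$ the cyclic shift on $\R^p$, consider
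\[
y_{j+1}=\theta w_j+\ip{\beta}{z_j}+\eta^y_{j+1},\qquad w_{j+1}=\eta^w_{j+1},\qquad z_{j+1}=2Pz_j+\eta^z_{j+1}.
\]
Here $\theta=A_{12}\in[0,1]$ and $\beta$ is drawn from $N(0,I_p/(4p))$. With probability $1-o(1)$ we have $\norm{\beta}_2\le1$, and then $\norm{A}_2\le3$. The law of $(w,z)$ does not depend on $(\theta,\beta)$. Given $(w,z)$, after averaging over $\beta$,
\[
(y_1,\dots,y_T)\sim N\big(\theta(w_0,\dots,w_{T-1}),\,K\big),\qquad K=I_T+\frac{Z^\top Z}{4p},\qquad Z=[z_0,\dots,z_{T-1}].
\]
Given $z$, the Kullback--Leibler divergence between the laws with parameters $\theta$ and $0$ is therefore at most $\theta^2\Tr(K^{-1})/2$.

Let $j_0=\lceil\log_2(2p^3)\rceil$. We claim that $\Tr(K^{-1})\le j_0+1$ with probability $1-o(1)$. This is clear if $T\le j_0$. Otherwise, extend the noise sequence to all times and write
\[
z_j=(2P)^j\zeta-e_j,\qquad\zeta=\sum_{i\ge1}(2P)^{-i}\eta^z_i,\qquad e_j=\sum_{i>j}(2P)^{j-i}\eta^z_i .
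\]
Each of $\zeta$ and $e_j$ has law $N(0,I_p/3)$. Since $T\le p$, the vectors $P^j\zeta$ with $j<T$ are distinct columns of a circulant matrix. Its singular values are the moduli of the Fourier sums of $\zeta$. The real part of each such sum is Gaussian with variance at least $p/6$. So all these singular values exceed $1/p$ with probability $1-O(p^{-1/2})$.

By Markov's inequality, $\sum_{j<T}\norm{e_j}_2^2\le p^4$ with probability $1-o(1)$. On these two events, the columns $z_{j_0},\dots,z_{T-1}$ form a matrix with least singular value at least $2^{j_0}/p-p^2\ge p^2$. By interlacing, $Z^\top Z$ has at least $T-j_0$ eigenvalues of size at least $p^4$. The claim follows.

Take $\theta^2=1/(4(j_0+1))$. By Pinsker's inequality, the two mixture laws of the trajectory are within total variation distance $1/4+o(1)$. So the two error probabilities of any test sum to at least $3/4-o(1)$. In $\cG(t)$ with $t\ge16/\theta^2$, the test $Y_{12}>\theta/2$ has both error probabilities below $0.03$. A reduction with error $1/4$ would give a test for the trajectory with total error at most $0.56+o(1)$. This is a contradiction, and $16/\theta^2\le C\log n$.

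\paragraph{Part (b).} Draw $A$ with i.i.d.\ $N(0,\tau^2)$ entries, where $\tau=r/(3\sqrt n)$. Then $\norm{A}_2\le r$ with probability $1-o(1)$. Put
\[
\xi=\frac{\ip{x_2}{Ax_1}}{\norm{x_1}_2\norm{x_2}_2},
\]
with $\xi=0$ if the denominator vanishes. For a true trajectory, the law of large numbers shows that $\xi$ converges in probability to $(r^2/9)(1+r^2/9)^{-1/2}\ge r^2/10$.

Now suppose $(x_1,x_2)$ is produced from the observation $Y$ of $\cG(t)$. We have $\E[A\mid Y]=\tau^2Y/(\tau^2+1/t)$. With probability $1-o(1)$, its spectral norm is at most $3\sqrt n\,\tau^2\sqrt t\le r^2/30$. The matrix $A-\E[A\mid Y]$ is independent of $(Y,x_1,x_2)$. It contributes to $\xi$ a conditionally Gaussian term of variance at most $\tau^2=o(1)$. The event $\{\xi>r^2/15\}$ thus has probability $1-o(1)$ for the true pair and $o(1)$ for the simulated pair. This rules out a reduction with error $1/2$. \qed

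\section{Proof of corollaries for examples}

\subsection{Proof of Corollary \ref{cor:convex}}

Let $\Lambda=T\Sigma_B$, let $D$ be the diameter of $\cK$ in the seminorm, and fix $A_0\in\cK$. Replacing an estimate by $A_0$ whenever it is further than $2D$ from $A_0$ does not increase the loss. So the loss may be assumed to be at most $3D$, and Theorem \ref{thm:stable}(a) gives
\[
\Risk\big(\cG((1+\varepsilon)\Lambda)\big)-3D\delta\le\Risk(\cL_T)\le\Risk\big(\cG((1-\varepsilon)\Lambda)\big)+3D\delta .
\]

For $\gamma\ge1$, convexity gives $A_0+(\cK-A_0)/\gamma\subset\cK$. Rescaling shows that $\Risk(\cG(\Lambda'/\gamma^2))\le\gamma\,\Risk(\cG(\Lambda'))$ for every $\Lambda'$. The two Gaussian risks above are therefore at least $(1+\varepsilon)^{-1/2}\Risk(\cG(\Lambda))$ and at most $(1-\varepsilon)^{-1/2}\Risk(\cG(\Lambda))$, respectively.

Finally, take $A,A'\in\cK$ with $\norm{A-A'}=D$. Then $\norm{(A-A')\Lambda^{1/2}}_F\le\sqrt{nT}\le T$. The points $A$ and $A+(A'-A)/T$ of $\cK$ thus have laws within total variation distance $1/2$ in $\cG(\Lambda)$. The two-point bound gives $\Risk(\cG(\Lambda))\ge D/(4T)$. Hence $3D\delta\le(\varepsilon/10)\,\Risk(\cG(\Lambda))$, and the result follows since $\varepsilon\le1/2$. \qed

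\subsection{Proof of Corollary \ref{cor:sparse}}

We use the following result (\cite{DJHS}; \cite[Chapter 8]{John}). Suppose a $k$-sparse vector in $\R^d$ is observed in white noise of level $\sigma$, with $k/d\to0$. Its minimax squared error is $(2+o(1))\sigma^2k\log(d/k)$, and soft thresholding attains this. The lower bound already holds on vectors with entries of modulus at most $\sigma\sqrt{2\log(d/k)}$.

Take $d=n^2$ and $\delta=T^{-3}$. Let $\varepsilon\to0$ so slowly that $T\varepsilon^3/((n+\ell)\ell)\to\infty$. Projecting estimates on the Frobenius ball of radius $\sqrt n$ does not increase the loss and bounds it by $4n$. Each reduction then changes the risk by at most $4n\delta=o(1/T)$.

Every $A\in\cK$ has $J(A)\le2$, so Theorem \ref{thm:stable}(b) followed by soft thresholding gives the upper bound. For the lower bound, let $\sigma^{-2}=(1+\varepsilon)T$. The $k$-sparse matrices with entries bounded as above have Frobenius norm at most $2\sqrt{n\log n/T}=o(\varepsilon)$. They lie in $\cK\cap\cA(0,\varepsilon)$, so Theorem \ref{thm:stable}(a) applies with $B=0$. \qed

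\subsection{Proof of Corollary \ref{cor:hard}}

The matrices in \eqref{eq:test} have spectral norm at most $\sqrt{k/n}\to0$. We may therefore use Theorem \ref{thm:stable}(a) with $B=0$, $\varepsilon=1/2$ and $\delta=1/n$. A trajectory can always be truncated, so it suffices to treat the two extreme values of $T$.

Let $T=\lceil Cn\log n\rceil$ and pass to $\cG(T/2)$. Reject if $k^{-1}\mathbf 1_P^\top Y\mathbf 1_{P'}>\frac12\sqrt{k/n}$ for some pair of $k$-subsets. Each of these statistics has variance $2/T$. Its mean is $0$ under the null, and $\sqrt{k/n}$ for the true pair under the alternative. Both error probabilities are at most $n^{2k}e^{-kT/(16n)}+\delta\to0$.

Now let $T=\lfloor ckn/\log n\rfloor$ and $\mu=\sqrt{3T/(2kn)}$. We use the rejection kernel of \cite{MW,BBH}. Let $\varphi_\mu$ be the $N(\mu,1)$ density. In a planted clique instance, replace each $1$ by a draw from $\varphi_\mu$, and each $0$ by a draw from the density proportional to $(2\varphi_0-\varphi_\mu)_+$. The latter is sampled, up to error $n^{-3}$, by $O(\log n)$ rounds of rejection from $\varphi_0$.

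For small $c$, the negative part of $2\varphi_0-\varphi_\mu$ has mass at most $n^{-3}$. A fair bit is thus sent to within $O(n^{-3})$ of $N(0,1)$. After division by $\sqrt{3T/2}$, the new matrix is within $O(1/n)$ of an observation of $\cG(3T/2)$ under the corresponding hypothesis in \eqref{eq:test}. Theorem \ref{thm:stable}(a) turns it efficiently into a trajectory, to which the assumed test applies. \qed

\end{document}
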